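\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\numberwithin{equation}{section}
\newcommand\eps{\varepsilon}
\newcommand\CC{\mathbb C}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\hh{\mathfrak h}
\newcommand\qq{\mathfrak q}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cT{\mathcal T}
\newcommand\cU{\mathcal U}
\newcommand\bC{\mathbf C}
\newcommand\bX{\mathbf X}
\newcommand\Bun{\operatorname{Bun}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\begin{document}

\title[Instanton counting at finite coupling]{Instanton counting at finite coupling: convergence to the Seiberg--Witten prepotential}
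\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple simply connected complex group and let $P\subset G$ be a parabolic subgroup. Braverman and Etingof proved that $\eps_1\eps_2$ times the logarithm of the corresponding instanton partition function tends to the instanton part of the Seiberg--Witten prepotential. Their theorem concerns the individual coefficients of a formal power series.

We prove it for the sum of the series, for all $G$ and $P$. The partition function converges and has no zeros on a polydisc of couplings independent of $\eps_1,\eps_2$, and the limit is uniform there. The pair $(\eps_1,\eps_2)$ may tend to zero in $\CC^2$ in any way that avoids exponentially thin neighbourhoods of the resonant hyperplanes. The whole expansion in $\eps_1,\eps_2$ is a Gevrey asymptotic expansion. For real $\eps_1,\eps_2$ and imaginary Coulomb parameter it is Borel summable to the exact answer. Neither the bound on the coupling nor the non-resonance condition can be dropped.
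\end{abstract}

\maketitle

\section{Introduction}

\subsection{The partition function}
Let $G$ be a simple simply connected complex group with maximal torus $T$, Cartan subalgebra $\hh$, root system $R$ and Weyl group $W$. Let $P\supset T$ be a parabolic subgroup with Levi group $M$. Consider $G$-bundles on $\mathbb P^2$, framed at infinity and reduced to $P$ along the horizontal axis. Let $\Bun^\beta$ be the component of degree $\beta$ of their moduli space, and let $\cU^\beta$ be its Uhlenbeck closure \cite{BFG}. Following \cite{Br,BE}, put
$$
Z_P=\sum_\beta\qq^\beta\int_{\cU^\beta}1,\qquad \cF_P=\eps_1\eps_2\ln Z_P .
$$
The integrals are equivariant for $L=T\times(\CC^*)^2$. They are homogeneous rational functions of $a\in\hh$ and $\eps=(\eps_1,\eps_2)\in\CC^2$, invariant under the Weyl group $W_M$ of $M$. The symbol $\qq^\beta$ is a monomial of total degree $|\beta|$ in finitely many couplings $q_i$, and one monomial $Q$ counts the second Chern class. For $P=G$ the only coupling is $Q$, and $Z_G$ is Nekrasov's function \cite{Ne}, which is symmetric in $\eps_1,\eps_2$. We write $g_\beta$ for the coefficient of $\qq^\beta$ in a series $g$.

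The main theorem of Braverman and Etingof \cite{BE} states that, coefficient by coefficient,
\begin{equation}\label{E:BE}
\lim_{\eps_1\to0}\lim_{\eps_2\to0}\cF_P=\cF^{inst}(a,Q).
\end{equation}
Here $\cF^{inst}$ is the instanton part of the Seiberg--Witten prepotential of the Toda system for the Langlands dual of the affine algebra of $G$. This gives no information at a non-zero value of the couplings. To obtain such information one has to control the zeros of $Z_P$ uniformly in $\eps$, although the poles of its coefficients accumulate at $\eps=0$.

\subsection{Non-resonant parameters}
Put $|\eps|=\max(|\eps_1|,|\eps_2|)$ and
$$
\chi_{\alpha,m,n}=\alpha(a)+m\eps_1+n\eps_2 .
$$
Given $\kappa>0$ and $\eps\ne0$, we call $(a,\eps)$ \emph{$\kappa$-non-resonant} if
\begin{equation}\label{E:nr}
|\chi_{\alpha,m,n}|\ge\exp\Bigl(-\kappa\,\frac{1+m|\eps_1|+n|\eps_2|}{|\eps|}\Bigr)
\end{equation}
for all $\alpha\in R$ and all integers $m,n\ge0$.

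This condition is mild. It holds for small $\eps$ if the numbers $\alpha(a)$ stay at a fixed distance from the cone $\RR_{\ge0}\eps_1+\RR_{\ge0}\eps_2$. For any $\eps$, the excluded $a$ in a bounded set have volume $O(e^{-\kappa/|\eps|})$. Indeed, if $|\eps|=|\eps_1|$, then for fixed $m$ the excluded values of $\alpha(a)$ lie in a strip of width $2e^{-\kappa/|\eps|-\kappa m}$.

For regular $a$ the coefficients of $\cF_P$ are regular at $\eps=0$ (Proposition \ref{P:reg}). Let $\cF_P^{(k)}$ be the series formed by their Taylor terms of degree $k$ in $\eps$. By \eqref{E:BE}, $\cF_P^{(0)}=\cF^{inst}$.

\begin{Thm}\label{T:main}
Let $\Omega\subset\hh$ be a compact set of regular elements and let $\kappa>0$. There are $r,C>0$ such that the following holds whenever $a\in\Omega$, $0<|\eps|\le1$, the pair $(a,\eps)$ is $\kappa$-non-resonant, and all $|q_i|\le r$.
\begin{enumerate}
\item The series $\cF_P$ and all the series $\cF_P^{(k)}$ converge. If $\eps_1\eps_2\neq0$, then $Z_P$ converges and its sum is not zero.
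\item One has $|\cF_P-\cF^{inst}(a,Q)|\le C|\eps|$.
\item More generally, for every $N\ge0$,
$$
\Bigl|\cF_P-\sum_{k<N}\cF_P^{(k)}\Bigr|\le C^{N+1}N!\,|\eps|^N .
$$
\end{enumerate}
\end{Thm}

There is no condition on $\eps_1/\eps_2$. In particular, the self-dual line $\eps_1=-\eps_2$ and the Nekrasov--Shatashvili line $\eps_2=0$ are included. Since the theorem remains valid close to the poles, it allows one to recover $\cF_P$ from its expansion.

\begin{Cor}\label{C:borel}
Let $a\in i\hh_\RR$ be regular and let $b\in\RR^2\setminus\{0\}$. For all sufficiently small couplings, the series $\sum_k\cF_P^{(k)}(a,b)z^k$ is Borel summable along the positive real axis. Its Borel sum is $\cF_P(a,zb)$ for small $z>0$.
\end{Cor}

Both restrictions in Theorem \ref{T:main} are necessary.

\begin{Prop}\label{P:sharp}
\begin{enumerate}
\item For every $G$ and generic $a\in i\hh_\RR$ there is $r'$ such that, for all small $\eps_1=\eps_2>0$, the function $Z_G$ is entire in $Q$ and has a zero with $|Q|\le r'$.
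\item Let $G=P=SL(2)$ and $\Omega=\{1/2\le|\alpha(a)|\le2\}$. For large $\kappa$, Theorem \ref{T:main} fails if $r>16e^{-\kappa}$.
\end{enumerate}
\end{Prop}

We do not determine the largest domain of couplings on which the limit holds, nor the behaviour of $Z_P$ outside that domain.

Let us compare Theorem \ref{T:main} with earlier work. For $G=P=SL(n)$ the formal statement was conjectured in \cite{Ne} and proved in \cite{NY,NO}. The limit shape argument of \cite{NO} also treats positive couplings, not necessarily small, for real parameters with $\eps_1=-\eps_2$. The later descriptions of $Z_G$ by $\mathcal W$-algebras \cite{BFN} and by topological recursion \cite{BBCC} are identities of formal series. Convergence of instanton sums at \emph{fixed} $\eps$ was studied for unitary groups in \cite{FM,ABT,LF}, using formulas special to those groups. The semiclassical limit of a rank one conformal block on the torus was obtained analytically in \cite{DGP}. We know of no earlier analytic form of \eqref{E:BE} for general $G$, nor of one for $SL(n)$ with arbitrary complex $\eps$.

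Theorem \ref{T:main} will be deduced from a bound on individual coefficients.

\begin{Thm}\label{T:coef}
Given $\Omega$ and $\kappa$, there is $C$ such that $|\cF_{P,\beta}(a,\eps)|\le C^{|\beta|}$ whenever $a\in\Omega$, $0<|\eps|\le1$, and \eqref{E:nr} holds for $m,n\le3|\beta|$.
\end{Thm}

\subsection{Plan of the proof}
In Section \ref{S:poles} we find the poles and residues of $Z_P$ by Givental's method \cite{Gi}. For $G=P=SL(n)$ this Zamolodchikov-type formula is in \cite{SB}. In Section \ref{S:bil} we deduce two bilinear relations. They are blowup equations, due to Nakajima and Yoshioka \cite{NY} for $SL(n)$ and used for other groups in \cite{KS}. Versions with a parabolic structure appear in \cite{JN} and are proved for $SL(2)$ in \cite{BFT}. These two sections supply tools, which we prove in the generality needed here.

The bilinear relations form a system of Cauchy--Kovalevskaya type for the logarithms. It gives Theorem \ref{T:coef} when $\eps$ is real and $\Im a$ is regular (Section \ref{S:real}). To reach all other parameters we use an inequality of Bernstein--Walsh type. The coefficients of $\cF_P$ have too many poles for this, counted with multiplicity. In Section \ref{S:log} we therefore divide $Z_P$ by its singular exponential factor. In degree $\beta$ the quotient has only $O(|\beta|)$ poles at each scale, and Section \ref{S:proof} shows that this is enough.

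Below, $C$ and $c$ denote positive constants which may change from line to line. They depend only on $G$, $P$, $\kappa$ and the compact sets under discussion. For a series $g$ without constant term and $0<\tau\le1$, a bound $|g_\beta|\le\tau C^{|\beta|}$ implies a bound of the same form for $e^g-1$ and $\ln(1+g)$. We use this without comment.

\section{Poles of the partition function}\label{S:poles}

\subsection{Notation}
Let $\Lambda$ be the coroot lattice, with the invariant form for which short coroots have square length $2$. Let $R_M$ be the set of roots of $M$ and $R_P$ the set of weights of $\mathfrak g/\mathfrak p$. We choose the positive roots so that they contain $R_P$.

A real affine root $\gamma=\alpha+n\delta$ is regarded as the linear function $\alpha(a)+n\eps_2$. Its coroot is $\gamma^\vee=\alpha^\vee+\frac n2(\alpha^\vee,\alpha^\vee)K$. The degrees $\beta$ lie in the quotient of $\Lambda\oplus\ZZ K$ by the coroots of $M$. The couplings $q_i$ correspond to the simple affine coroots outside $M$, and $Q=\qq^K$. The exponent of the affine coupling $q_0$ is the instanton number $d$.

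Let $\Phi_P$ consist of the $\alpha+n\delta$ with $n\ge1$, or with $n=0$ and $\alpha\in R_P$. Call $\chi_{\alpha,m,n}=\gamma+m\eps_1$ \emph{admissible} if $\gamma\in\Phi_P$ and $m\ge1$. With $t_j=e^{\eps_j}$, the sum of $e^\chi$ over all admissible $\chi$ is
$$
\cT_P(a)=\cT_P(a,\eps)=\frac{t_1}{1-t_1}\Bigl(\sum_{\alpha\in R_P}e^{\alpha(a)}+\frac{t_2}{1-t_2}\sum_{\alpha\in R}e^{\alpha(a)}\Bigr).
$$
The horizontal and vertical axes $\bC$ and $\bX$ have weights $\eps_1$ and $\eps_2$. The integral of $1$ over a representation is the inverse product of its weights.

\begin{Prop}\label{P:res}
\begin{enumerate}
\item Away from $\eps_1\eps_2=0$ the poles of $Z_{P,\beta}$ are simple. They lie on the hyperplanes $\chi=0$, where $\chi=\gamma+m\eps_1$ is admissible and $m\gamma^\vee\le\beta$.
\item On an admissible hyperplane put $a'=a+m\eps_1\alpha^\vee$. There $\cT_P(a)-\cT_P(a')-1$ is a finite sum of terms $e^w$ with $w\neq0$, and exactly $2m-1$ of the $w$ are multiples of $\eps_1$. With $\rho_{\gamma,m}=\prod w^{-1}$, we have on this hyperplane
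\begin{equation}\label{E:res}
(\chi Z_P)(a)=\rho_{\gamma,m}\,\qq^{m\gamma^\vee}Z_P(a').
\end{equation}
\item For $\beta\ne0$, the degree of $Z_{P,\beta}$ as a rational function of $a$ is negative.
\end{enumerate}
\end{Prop}

\subsection{Stable maps}
We recall the construction of \cite[\S\S4, 9]{BFG}. Kashiwara's flag scheme $\cG$ classifies $G$-bundles on $\bX$ with a $P$-structure at $0$ and a trivialization on the formal neighbourhood of $\infty$. The tangent weights at its base point $e$ are the $\gamma\in\Phi_P$ and the $n\eps_2$ with $n\ge1$. The space $\Bun^\beta$ consists of the based maps $(\bC,\infty)\to(\cG,e)$ of degree $\beta$. The affine variety $\cU^\beta$ is its closure in the product of the space of based quasi-maps with $\operatorname{Sym}^d(\bX\setminus\infty)$. The second component records the horizontal lines on which the bundle is non-trivial.

Let $\cM^\beta$ be the stack of genus zero stable maps $\Sigma\to\bC\times\cG$ of degree $(1,\beta)$ which have no bubble over $\infty$ and send $\infty$ to $e$.

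\begin{Lem}
The stack $\cM^\beta$ is smooth, Deligne--Mumford and of finite type. It has an equivariant proper birational morphism to $\cU^\beta$. Hence $Z_{P,\beta}=\int_{\cM^\beta}1$.
\end{Lem}

\begin{proof}
For $G/P$ in place of $\cG$ this is the usual Kontsevich resolution. We explain why the infinite dimension of $\cG$ does no harm.

The fixed locus $\cG^T$ is a disjoint union of affine spaces and contains no complete curve. So the complete curves invariant under $T\times\CC^*$ are the root curves. Only finitely many connected unions of these contain $e$ and have degree $\le\beta$. Choose a bound on the Harder--Narasimhan type such that the resulting open set $\cG'\subset\cG$ contains them all.

For a cocharacter contracting the big cell, the weights of the Pl\"ucker coordinates are bounded on one side, so every complete curve has a limit. Successive limits of this kind take any connected curve of degree $\beta$ through $e$ to one of the above unions. Thus the curve itself lies in $\cG'$.

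A sufficiently deep congruence subgroup at $\infty\in\bX$ acts freely on $\cG'$, with smooth quasi-projective quotient. This subgroup is pro-unipotent, so based genus zero maps to $\cG'$ and to the quotient are the same. Hence $\cM^\beta$ is a Deligne--Mumford stack of finite type. As $T\cG$ is globally generated, deformations are unobstructed. So $\cM^\beta$ is smooth and $\Bun^\beta$ is dense in it.

A stable map defines a quasi-map in the usual way. It also defines a bundle on $\Sigma\times\bX$, and the determinant of $R\Gamma(\Sigma,\operatorname{ad}(-\infty))$ cuts out a divisor on $\bX\setminus\infty$. Over $\Bun^\beta$ this is a fixed multiple of the divisor of non-trivial lines. By normality we obtain a morphism $\cM^\beta\to\cU^\beta$. It is proper by the valuative criterion: given a quasi-map over a discrete valuation ring, blow up its base ideal and stabilize.
\end{proof}

\subsection{Proof of Proposition \ref{P:res}}
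For $\beta\neq0$ there are no $T$-fixed points in $\Bun^\beta$. Thus each component of $(\cM^\beta)^T$ has a normal bundle of positive rank, and localization with respect to $T$ gives (3).

Let $\chi$ be a weight of $L$ proportional to neither $\eps_1$ nor $\eps_2$, and let $L'$ be the identity component of its kernel. If $(\cU^\beta)^{L'}$ is a point, then $(\cM^\beta)^{L'}$ is proper. Localization with respect to $L'$ then shows that there is no pole along $\chi=0$.

At any $L'$-fixed point of $\cU^\beta$, both the defect and the divisor on $\bX$ are supported at $0$. So the point is determined by its underlying based map $f$. In exponential coordinates on the big cell, the Taylor coefficients of $f$ at $\infty$ have weights $\gamma+m\eps_1$ and $n\eps_2+m\eps_1$. Only those proportional to $\chi$ can be non-zero. If $\chi$ does not involve $a$, then $f$ lands in $\cG^T$ and is constant. In the only remaining case we may take $\chi=\gamma+m\eps_1$ admissible, and
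$$
f(z)=f_s(z)=\exp(sz^{-m}E_\gamma)\,e ,\qquad s\in\CC .
$$
For $s\ne0$ this map has degree $m\gamma^\vee$, and $f_s(0)=s_\gamma e$.

The Taylor coefficient $s$ is an equivariant proper map from $(\cM^\beta)^{L'}$ to a line of weight $\chi$. Localization gives $Z_{P,\beta}=\chi^{-1}s_*(1/\operatorname{eu}(\mathsf N))$, where $\mathsf N$ is the normal bundle. Hence the pole is simple, and the restriction of $\chi Z_{P,\beta}$ to $\chi=0$ is the $L'$-equivariant integral of $1/\operatorname{eu}(\mathsf N)$ over the fibre $s=1$.

This fibre consists of $f_1$ with an $L'$-fixed tree of degree $\beta'=\beta-m\gamma^\vee$ attached at $0$. Replace $f_1$ by the constant map to $s_\gamma e$. This identifies the fibre with the whole $L'$-fixed locus in the analogue of $\cM^{\beta'}$ based at $s_\gamma e$. Indeed, $\gamma$ is not a tangent weight at $s_\gamma e$, so every $L'$-fixed map based there is constant. In $K$-theory the two normal bundles differ by the moving part of
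$$
V=H^0(\bC,f_1^*T\cG(-\infty)).
$$
On $\chi=0$ the reflection $s_\gamma$ sends $a$ to $a'$. We obtain \eqref{E:res}, with $\rho_{\gamma,m}$ the inverse product of the non-zero weights of $V$.

Localization on $\bC$ gives
$$
\operatorname{ch}V=\frac{t_1}{1-t_1}\bigl(\operatorname{ch}T_e\cG-\operatorname{ch}T_{s_\gamma e}\cG\bigr)=\cT_P(a)-\cT_P(a').
$$
Finally, split $T\cG$ along the root curve into equivariant line bundles. A summand with weight $\gamma'$ at $e$ contributes weights in $\gamma'+\ZZ\eps_1$. On $\chi=0$ these are multiples of $\eps_1$ only for $\gamma'=\gamma$. That summand is the tangent bundle of the curve, and it contributes $j\eps_1$ for $-m<j\le m$. \qed

\section{Bilinear relations}\label{S:bil}

\subsection{Gamma factors}
Until the end of the proof of Proposition \ref{P:bil}, the numbers $\eps_1,\eps_2$ are real with irrational ratio. Given an expression $\cT$ such as $\cT_P$, expand it as $\sum n_we^w$ with $\Re w\to+\infty$. Let $\Gamma[\cT]$ be the zeta-regularized product $\prod w^{-n_w}$. It is a ratio of products of Barnes gamma functions, meromorphic in $a$, with the divisor indicated by the product. We have $\Gamma[e^w]=1/w$ and $\Gamma[\cT+\cT']=\Gamma[\cT]\Gamma[\cT']$.

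Write $\qq^{\mu+dK}=e^{x(\mu)+dt}$, where $x\in\hh^*$ vanishes on the coroots of $M$. A dot denotes $\partial/\partial t$, which acts on power series as $q_0\,\partial/\partial q_0$. Put
$$
\Pi_P=\Gamma[\cT_P]^{-1}\exp\Bigl(\frac{x(a)}{\eps_1}-\frac{t\,(a,a)}{2\eps_1\eps_2}\Bigr),\qquad \widetilde Z_P=\Pi_PZ_P .
$$
On $\chi_{\alpha,m,n}=0$ the shift $a\mapsto a+m\eps_1\alpha^\vee$ multiplies the exponential by $\qq^{m\gamma^\vee}$. We call the product $A$ of this exponential with a power series \emph{quasi-invariant} if the coefficients of the series are entire in $a$ and
$$
A(a)=A(a+m\eps_1\alpha^\vee)\quad\text{on }\chi_{\alpha,m,n}=0,\qquad\text{for all }\alpha\in R,\ m,n\in\ZZ .
$$
Conditions of this type go back to \cite{CV}.

\begin{Lem}\label{L:qi}
\begin{enumerate}
\item If $\eps_1,\eps_2>0$, then $\widetilde Z_P$ is quasi-invariant.
\item Let $\eps_1,\eps_2>0$, and let $V$ be a power series whose coefficients are rational in $a$ of negative degree. If $\Pi_PV$ is quasi-invariant, then $V=0$.
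\item If $\eps_1<0<\eps_2$, then $\widetilde Z_G$ is $W$-invariant and has only simple poles, on hyperplanes $\chi_{\alpha,m,n}=0$. For all $\alpha\in R$ and $m,n\in\ZZ$, the residues of $\widetilde Z_G(a)$ and $\widetilde Z_G(a+n\eps_2\alpha^\vee)$ along $\chi_{\alpha,m,n}=0$ add up to zero.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) The function $\Gamma[\cT_P]$ has no zeros, and it has simple poles exactly on the admissible hyperplanes. So the coefficients of $\widetilde Z_P$ are entire. On an admissible hyperplane,
$$
\chi\Gamma[\cT_P(a)]=\Gamma[\cT_P(a)-1]=\rho_{\gamma,m}\Gamma[\cT_P(a')],
$$
so \eqref{E:res} is the required identity. The case $\gamma\in\Phi_P$, $m<0$ is the same identity with $a$ and $a'$ interchanged. The case $m=0$ is trivial, and the case $-\gamma\in\Phi_P$ follows by changing all signs. For $\gamma\in R_M$ the identity follows from $W_M$-invariance.

(2) Let $\beta$ be minimal with $V_\beta\ne0$. By quasi-invariance and minimality, the entire function $V_\beta/\Gamma[\cT_P]$ vanishes on all admissible hyperplanes. So $V_\beta$ is a polynomial of negative degree, a contradiction.

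(3) Now $\cT_G=-\sum e^{\chi_{\alpha,m,n}}$, summed over $\alpha\in R$, $m\le0$, $n\ge1$. So $\Pi_G$ has simple poles for $m\le0$, $n\ge1$, while $Z_G$ has simple poles for $m,n\ge1$. There is no pole for $n=0$. Changing all signs if necessary, we may assume $n\ge1$. Write $\chi=\chi_{\alpha,m,n}$ and $a''=a+n\eps_2\alpha^\vee$.

Let $m\ge1$. The term $e^{-\chi}$ occurs in $\cT_G(a'')$ with coefficient $-1$. On $\chi=0$ we have $a''=s_\alpha a'$, and therefore
$$
\frac{\chi}{\Gamma[\cT_G(a'')]}=-\frac1{\Gamma[\cT_G(a')+1]}=-\frac{\rho_{\gamma,m}}{\Gamma[\cT_G(a)]}.
$$
The claim now follows from \eqref{E:res}. The case $m\le-1$ is the same statement for $(-\alpha,-m,n)$, with $a$ and $a''$ interchanged. For $m=0$ we have $s_\alpha a''=a-\chi\alpha^\vee$, and this substitution changes the sign of $\chi$.
\end{proof}

\subsection{The lattice sum}
Put $\eps'=(\eps_1,\eps_2-\eps_1)$ and $\eps''=(\eps_1-\eps_2,\eps_2)$. For $\mu\in\Lambda$ put
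$$
\hat\mu=\mu+\tfrac12(\mu,\mu)K,\qquad\lambda_\mu=(a,\mu)+\tfrac12(\eps_1+\eps_2)(\mu,\mu).
$$
With $k_\gamma=\alpha(\mu)-n$ for $\gamma=\alpha+n\delta$, define
$$
l^P_\mu=\prod_{\gamma\in\Phi_P}\ \prod_{1\le i\le k_\gamma}(\gamma+i\eps_1)\cdot\prod_{\gamma\in\Phi_P\cup R_M}\ \prod_{0\le i<k_\gamma}(-\gamma-i\eps_1).
$$
The sum of $e^w$ over the linear factors $w$ of $l_\mu^P$ equals
$$
\cT_P(a,\eps)-\cT_P(a+\eps_1\mu,\eps')-\cT_G(a+\eps_2\mu,\eps'').
$$
To check this, let $k=\alpha(\mu)$. For $P=G$ the coefficient of $e^{\alpha(a)}$ in the last expression is
$$
\sum_{i,j\ge1,\ i+j\le k}t_1^it_2^j+\sum_{i,j\ge0,\ i+j<-k}t_1^{-i}t_2^{-j},
$$
and for $\alpha\in R_P$ one adds $t_1(1-t_1^k)/(1-t_1)$. Multiplying the exponential factors as well, we get
\begin{equation}\label{E:Pi}
\Pi_P(a+\eps_1\mu,\eps')\,\Pi_G(a+\eps_2\mu,\eps'')=\Pi_P(a,\eps)\,\qq^{\hat\mu}/l^P_\mu .
\end{equation}

\begin{Lem}\label{L:l}
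Let $\mu\ne0$. Then $\hat\mu\ge0$, the product $l_\mu^P$ has at least two factors, and $l_\mu^G$ has at least four. For any values of $a$ and $\eps$, some factor of $l_\mu^P$ has modulus at least $c|\mu|^{-2}|\lambda_\mu|$, and two factors of $l^G_\mu$ have modulus at least $c|\mu|^{-1}(|(a,\mu)|+|\eps|)$.
\end{Lem}

\begin{proof}
Let $\mathbf d$ be the affine coweight with $\delta(\mathbf d)=1$ and $R(\mathbf d)=0$. Take the shortest element $w$ of the affine Weyl group with $w\mathbf d=\mathbf d-\hat\mu$. Telescoping along a reduced word for $w$ writes $\hat\mu$ as a sum of at most $C|\mu|$ positive coroots $\gamma^\vee$ with $k_\gamma=-\gamma(w\mathbf d)\ge1$. Thus $\hat\mu\geq0$ and
$$
(a,\mu)+\tfrac12\eps_2(\mu,\mu)=\sum\tfrac12(\alpha^\vee,\alpha^\vee)\,\gamma .
$$
For each $\gamma$ in this sum, $-\gamma$ is a factor of $l_\mu^P$. At least one of them has $n\ge1$, and for it $\gamma+\eps_1$ is also a factor. So $\eps_1$ is a sum of two factors, and the claims about $l^P_\mu$ follow.

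The product $l^G_\mu$ does not depend on the choice of positive roots, so we may take $\mu$ antidominant. Then all the above $\gamma$ have $n\ge1$, and hence $\alpha(\mu)\ge2$. For such $\alpha$ the four forms
$$
-\alpha,\quad-\alpha-\eps_1,\quad-\alpha-\eps_2,\quad\alpha+\eps_1+\eps_2
$$
are factors of $l_\mu^G$. Any three of them are linearly independent, so two of them have modulus at least $c(|\alpha(a)|+|\eps|)$. It remains to take the $\alpha$ for which $|\alpha(a)|$ is largest.
\end{proof}

\begin{Prop}\label{P:bil}
Let $0<\eps_1<\eps_2$, $A=\widetilde Z_P(\cdot,\eps')$ and $B=\widetilde Z_G(\cdot,\eps'')$. Put
$$
\{A,B\}(a)=\sum_{\mu\in\Lambda}A(a+\eps_1\mu)B(a+\eps_2\mu).
$$
Then $\eps_1\{\dot A,B\}+\eps_2\{A,\dot B\}=0$. If $P=G$, then also $\eps_1\{\ddot A,B\}+\eps_2\{\dot A,\dot B\}=0$.
\end{Prop}

\begin{proof}
The sums converge $q_0$-adically by \eqref{E:Pi}. We first show that $\{A,B\}$ is quasi-invariant for $\eps$. The argument uses only Lemma \ref{L:qi}(1) for $A$ and Lemma \ref{L:qi}(3) for $B$, so it applies equally to their $t$-derivatives.

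Fix $\chi=\chi_{\alpha,m,n}$ with $m,n\in\ZZ$. For $\mu\in\Lambda$ put $s=m+n-\alpha(\mu)$ and $\mu^*=\mu+s\alpha^\vee$. The map $\mu\mapsto\mu^*$ is an involution, and
$$
\chi(a,\eps)=\chi_{\alpha,s,n}(a+\eps_1\mu,\eps')=\chi_{\alpha,m,s}(a+\eps_2\mu,\eps'').
$$
So on $\chi=0$ the $A$-factors of the terms $\mu$ and $\mu^*$ agree, and the residues of their $B$-factors add up to zero. Hence $\{A,B\}$ has no poles.

Consider the reflections
$$
\sigma a=s_\alpha a-n\eps_2\alpha^\vee,\qquad\sigma'a=s_\alpha a-n(\eps_2-\eps_1)\alpha^\vee .
$$
On $\chi=0$ we have $\sigma a=a+m\eps_1\alpha^\vee$ and $\sigma'(a+\eps_1\mu)=a+\eps_1\mu^*$. In the sum for $\{A,B\}(\sigma a)$, substitute $s_\alpha\mu+n\alpha^\vee$ for $\mu$. Since $B$ is $W$-invariant, we get
$$
\{A,B\}(a)-\{A,B\}(\sigma a)=\sum_\mu g(a+\eps_1\mu)B(a+\eps_2\mu),\qquad g=A-A\circ\sigma'.
$$
Each $g(a+\eps_1\mu)$ vanishes on $\chi=0$. So the value of the right side there is
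$$
\tfrac12\sum_\mu(\partial_{\alpha^\vee}g)(a+\eps_1\mu)\cdot\bigl(\chi B(a+\eps_2\mu)\bigr)\big|_{\chi=0}.
$$
The function $\partial_{\alpha^\vee}g$ is $\sigma'$-invariant, so the terms $\mu$ and $\mu^*$ cancel again. This proves quasi-invariance.

By \eqref{E:Pi}, the first expression in the proposition is $\Pi_PV$, where
$$
V=\sum_\mu\frac{\qq^{\hat\mu}}{l_\mu^P}\,(\lambda_\mu+\eps_1\partial_t^{A}+\eps_2\partial_t^{B})\,Z_P(a+\eps_1\mu,\eps')\,Z_G(a+\eps_2\mu,\eps'').
$$
Here $\partial_t^A$ and $\partial_t^B$ act on the first and second factor. By Proposition \ref{P:res}(3) and Lemma \ref{L:l}, all coefficients of $V$ have negative degree in $a$. So $V=0$ by Lemma \ref{L:qi}(2).

To the second expression add the first one, now known to vanish, multiplied by $(a,a)/(2\eps_1(\eps_2-\eps_1))$. The result has the same form as before, with one more operator in each term. This operator has degree at most one in $a$, and it does not involve $a$ when $\mu=0$. Since $l_\mu^G$ has at least four factors, Lemma \ref{L:qi}(2) applies again.
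\end{proof}

\subsection{A recursion for the logarithms}
Put
$$
F=\eps_1\eps_2\ln Z_G,\qquad S=\eps_1\ln(Z_P/Z_G),\qquad\text{so that}\quad\cF_P=F+\eps_2S .
$$
Let $F',S'$ be these series at $\eps'$, let $F''$ be $F$ at $\eps''$, and put $H=(F''-F')/(\eps_2-\eps_1)$. In a term indexed by $\mu$, let $g[s_0,\dots,s_j]$ denote the $j$-th divided difference of the function $s\mapsto g(a+s\mu)$. In particular $g[s]=g(a+s\mu)$. Set
$$
E_\mu=-F'[0,\eps_1,\eps_2]-H[0,\eps_2],\qquad u_\mu=\lambda_\mu-\dot F'[\eps_1,\eps_2]-\dot H[\eps_2].
$$
The ratio of the $\mu$-th term of $\{A,B\}$ to the term $\mu=0$ is $\qq^{\hat\mu}e^{E_\mu+S'[0,\eps_1]}/l_\mu^P$. In the $\mu$-th term,
$$
\eps_1\dot A/A+\eps_2\dot B/B=u_\mu+\dot S'[\eps_1],
$$
and $u_0=-\dot H$. So the first relation of Proposition \ref{P:bil}, for $G$ and for $P$, reads
\begin{align}
\dot H&=\sum_{\mu\ne0}\frac{Q^{(\mu,\mu)/2}}{l^G_\mu}\,e^{E_\mu}u_\mu,\label{E:r1}\\
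\dot S'&=\dot H-\sum_{\mu\ne0}\frac{\qq^{\hat\mu}}{l^P_\mu}\,e^{E_\mu+S'[0,\eps_1]}\bigl(u_\mu+\dot S'[\eps_1]\bigr).\label{E:r2}
\end{align}
From the second relation subtract the first one times $(\dot A/A)(a)$, and multiply by $\eps_2-\eps_1$. This gives
\begin{equation}\label{E:r3}
\ddot F'=-\sum_{\mu\ne0}\frac{Q^{(\mu,\mu)/2}}{l^G_\mu}\,e^{E_\mu}\Bigl(\ddot F'[\eps_1]+\bigl(\dot F'[0,\eps_1]-(a,\mu)-\tfrac{\eps_1}2(\mu,\mu)\bigr)u_\mu\Bigr).
\end{equation}
Coefficientwise these are identities between rational functions, proved for a Zariski dense set of $\eps$. Hence they hold identically. Every term with $\mu\ne0$ is divisible by $q_0$, so they determine $F'$, $H$ and $S'$ recursively from $S^0=S|_{q_0=0}$.

\section{Poles of the logarithm}\label{S:log}

We begin with the initial term $S^0$, which does not depend on $\eps_2$.

\begin{Lem}\label{L:fin}
One has $|S^0_\beta|\le C^{|\beta|}$ whenever $\Im\alpha(a)\ge1$ for all positive roots and $|\Im\eps_1|\le1/(2|\beta|)$. In particular, $S^0_\beta$ has no pole along $\eps_1=0$.
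\end{Lem}

\begin{proof}
By \cite{Br}, the series $Z_P|_{q_0=0}$ is the equivariant $J$-function of $G/P$ at the base point, without its exponential prefactor. We write the quantum differential equation \cite{Gi} for the sum of the Schubert divisors in the Schubert basis. It provides series $v_w$, $w\in W/W_M$, with $v_1=Z_P|_{q_0=0}$, $v_w|_{q=0}=\delta_{w,1}$, and
$$
(\eps_1\partial+\nu_w(a))v_w=\sum_{w'}c_{ww'}(q)v_{w'},\qquad\partial=\sum_iq_i\frac{\partial}{\partial q_i}.
$$
Here $\nu_1=0$, and the other $\nu_w$ are non-empty sums of positive roots. By the equivariant quantum Chevalley formula \cite{Mi}, the $c_{ww'}$ are polynomials in $q$ which do not depend on $a$. Moreover $c_{ww'}(0)=0$ unless $\ell(w')=\ell(w)+1$.

Put $y_w=v_w/v_1$. Then $\partial S^0=\sum_wc_{1w}y_w$, and the vector $y=(y_w)_{w\ne1}$ satisfies
$$
(\eps_1\partial+\nu-c(0))\,y=p(q,y),
$$
where $p$ is a fixed polynomial with $p(0,y)=O(|y|^2)$. In degree $k\le|\beta|$ the matrix on the left is triangular. Its off-diagonal entries are fixed and its diagonal entries have modulus at least $1/2$, so its inverse is uniformly bounded. Up to degree $|\beta|$ the series $y$ is therefore majorized by the solution of a fixed polynomial equation. That solution converges by the implicit function theorem.
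\end{proof}

\begin{Prop}\label{P:reg}
The coefficients of $F$, $S$ and $\cF_P$ have no poles along $\eps_1\eps_2=0$.
\end{Prop}

\begin{proof}
Consider the rational functions whose denominators are products of forms $\chi_{\alpha,m,n}$, $m,n\in\ZZ$. They form a ring which is closed under the shifts and divided differences above. It contains the coefficients of $S^0$. By \eqref{E:r1}--\eqref{E:r3} and induction, it contains those of $F'$, $H$ and $S'$.
\end{proof}

At $\eps_1=0$ the poles $\gamma+m\eps_1=0$ merge. The next lemma bounds the order of the resulting pole.

\begin{Lem}\label{L:mult}
Let $\gamma\in\Phi_P$, and let $k(\beta)$ be the largest $k$ with $k\gamma^\vee\le\beta$. The pole of $\cF_{P,\beta}|_{\eps_1=0}$ along $\gamma=0$ has order at most $2k(\beta)$.
\end{Lem}

\begin{proof}
Give generic values to $\eps_2$ and to the component of $a$ orthogonal to $\alpha^\vee$. The remaining variables are $\gamma$ and $\eps_1$. Near the origin, the coefficients of $g=\eps_1\ln Z_P$ have poles only on the lines $\gamma+m\eps_1=0$, $m\ge1$. By Weierstrass division $g=g^++g^-$, where the coefficients of $g^+$ are holomorphic at the origin, and those of $g^-$ are rational in $\gamma$ and vanish at $\gamma=\infty$.

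Put $V=e^{g^-/\eps_1}=Z_Pe^{-g^+/\eps_1}$. By the first formula, $V-1$ is the sum of its polar parts in $\gamma$. By the second, its poles are simple, with residues given by \eqref{E:res}. Thus
$$
V(\gamma)=1+\sum_{m\ge1}\frac{\rho_{\gamma,m}\,\qq^{m\gamma^\vee}}{\gamma+m\eps_1}\,V(m\eps_1)\exp\frac{g^+(m\eps_1)-g^+(-m\eps_1)}{\eps_1}.
$$
The exponential is regular at $\eps_1=0$, and $\rho_{\gamma,m}=O(\eps_1^{1-2m})$ by Proposition \ref{P:res}(2). By induction on $\beta$ we get $V_\beta(y\eps_1)=O(\eps_1^{-2k(\beta)})$ for each fixed $y$ which is not a negative integer.

Since $k(\beta)+k(\beta')\le k(\beta+\beta')$, the same estimate holds for $\ln V$, and hence for $g^-$. So the numerator of $g^-_\beta$ vanishes at the origin to order at least the degree of its denominator minus $2k(\beta)$. Setting $\eps_1=0$ gives the claim.
\end{proof}

\subsection{The reduced partition function}
Define
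\begin{equation}\label{E:N}
\cN=Z_P\exp\Bigl(-\frac{\cF_P(\eps_1,0)+\cF_P(0,\eps_2)-\cF_P(0,0)}{\eps_1\eps_2}\Bigr).
\end{equation}
Given $b\ge1$, put $\omega(m,n)=1$ if $m,n\ge1$ and $mn\le b$. Put $\omega(m,0)=\omega(0,m)=\lfloor3b/m\rfloor$ for $m\geq1$, and $\omega(m,n)=0$ otherwise.

\begin{Cor}\label{C:den}
Let $a$ be regular and $b=|\beta|$. The coefficients of $\qq^\beta$ in
\begin{equation}\label{E:four}
\cN,\qquad F(\eps_1,0),\qquad F(0,\eps_2),\qquad S(0,\eps_2)
\end{equation}
become polynomials in $\eps$ after multiplication by $\prod_{\alpha,m,n}\chi_{\alpha,m,n}^{\omega(m,n)}$.
\end{Cor}

\begin{proof}
By Lemma \ref{L:mult} for $G$ and for $P$, the poles of $F_\beta(0,\eps_2)$ and $S_\beta(0,\eps_2)$ along $\chi_{\alpha,0,n}=0$ have order at most $2|\beta|/n$. The symmetry of $Z_G$ gives the corresponding bound for $\cF_P(\eps_1,0)=F(\eps_1,0)$. These bounds are linear in $\beta$, so they pass to the exponential in \eqref{E:N}. The factor $Z_P$ adds only the simple poles of Proposition \ref{P:res}(1). Finally, $\ln\cN$ has no poles along $\eps_1\eps_2=0$, by Proposition \ref{P:reg}.
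\end{proof}

\section{Estimates for real $\eps_1$ and $\eps_2$}\label{S:real}

We need the following form of the Bernstein--Walsh inequality. For an affine function $\chi(z)=w+\sum_jm_jz_j$ with real $m_j$ and $\Im w\ne0$, put
$$
\chi^*(z)=\Re\chi(z)+i\Bigl(|\Im w|+\sum_j|m_j\Im z_j|\Bigr).
$$

\begin{Lem}\label{L:BW}
Let $\phi$ be a polynomial on $\CC^s$ divided by a product of such functions $\chi_k$. Then
$$
|\phi(z)|\le\sup_{\RR^s}|\phi|\cdot\prod_k\bigl|\chi_k^*(z)/\chi_k(z)\bigr| .
$$
\end{Lem}

\begin{proof}
Let $\xi_j$ be independent standard Cauchy random variables, and put $\tilde z_j=\Re z_j+|\Im z_j|\xi_j$. The sum $\sum m_j|\Im z_j|\xi_j$ is a Cauchy variable of scale $\sum|m_j\Im z_j|$. By Poisson's formula, the mean of $\ln|\chi(\tilde z)|$ is therefore $\ln|\chi^*(z)|$.

For any polynomial $p$, the mean of $\ln|p(\tilde z)|$ is at least $\ln|p(z)|$. This follows by factoring $p$ in one variable at a time. Apply it to the numerator of $\phi$, whose modulus at the real point $\tilde z$ is at most $\sup_{\RR^s}|\phi|\prod_k|\chi_k(\tilde z)|$.
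\end{proof}

\begin{Prop}\label{P:real}
Let $Y\subset\hh_\RR$ be a compact set of regular elements. There is $C$ such that $|F_\beta|$, $|S_\beta|$ and $|\cN_\beta|$ are at most $C^{|\beta|}$ for all $a$ with $\Im a\in Y$ and all $\eps\in\RR^2$.
\end{Prop}

\begin{proof}
\emph{Step 1: the series $S^0$.} Put $S^{00}=S^0|_{\eps_1=0}$ and
$$
\cN^0=e^{(S^0-S^{00})/\eps_1}=Z_P|_{q_0=0}\;e^{-S^{00}/\eps_1}.
$$
Lemma \ref{L:fin} and Cauchy's inequality in $\eps_1$ give, for $\beta\ne0$ and real $\eps_1$,
\begin{equation}\label{E:fin}
|S^{00}_\beta|\le C^{|\beta|},\qquad|\cN^0_\beta|\le C^{|\beta|}/(1+|\eps_1|),
\end{equation}
provided that $\Im\alpha(a)\ge1$ for all positive roots. By Proposition \ref{P:res}(1) and Lemma \ref{L:mult}, both functions have denominators with $O(|\beta|)$ factors $\alpha(a)+m\eps_1$, $m\geq0$.

Let $\eta\in\hh_\RR$ take the value $1$ on all simple roots, and fix $y$ large in terms of $Y$. For $\Im a\in Y$, restrict our functions to the line $a+(z+iy)\eta$ and apply Lemma \ref{L:BW} at $z=-iy$. Each factor has $|\chi|\ge c$ and $|\chi^*|\le|\chi|+C$. Hence \eqref{E:fin} holds for $\Im a\in Y$ as well. Since $S^0=S^{00}+\eps_1\ln\cN^0$, we obtain $|S^0_\beta|\le C^{|\beta|}$ there.

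\emph{Step 2: the series $F$ and $S$.} We may assume that $Y$ lies in an open ball $Y'$ of radius at most $1$ whose closure consists of regular elements. On the tube $\Im a\in Y'$, let $\varrho(a)$ be the distance from $\Im a$ to $\partial Y'$. For a series $g=\sum g_\theta\qq^\theta$ not involving $q_0$, put
$$
\|g\|_k=\sum_\theta r_0^{|\theta|}\sup\varrho^k|g_\theta| .
$$
Here $r_0\le1$ is so small that $\|\partial_\mu S^0\|_0\le C|\mu|$. This is possible by Step 1 for a slightly larger ball.

We have $\|gg_1\|_{k+k_1}\le\|g\|_k\|g_1\|_{k_1}$ and $\|g\|_{k+1}\le\|g\|_k$. Cauchy's inequality on a disc of radius $\varrho/(k+1)$ gives Nagumo's inequality (see \cite{Wa})
$$
\|\partial_\mu g\|_{k+1}\le e(k+1)|\mu|\,\|g\|_k .
$$
Real translations preserve these norms. Hence a $j$-th divided difference of $g$ with real nodes has norm at most that of $\partial^j_\mu g$.

Write $g_d$ for the coefficient of $q_0^d$, and put $\langle g\rangle=\sum_d\|g_d\|_{2d}\,\zeta^d$. This is submultiplicative for the coefficientwise order $\ll$. Put
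$$
X(\zeta)=\sum_{d\ge1}\bigl(d^2\|F'_d\|_{2d-2}+d\|H_d\|_{2d-2}+d\|S'_d\|_{2d-2}\bigr)\zeta^d .
$$
In the sums of \eqref{E:r1}--\eqref{E:r3}, count dots and divided differences together. Then $F'$ always occurs with order two, and $H$ and $S'$ with order one. So each of these expressions $g$ satisfies $\langle g\rangle\ll C|\mu|^2(1+X)$.

The products $l_\mu^P$ and $l^G_\mu$ have $O(|\mu|^2)$ factors, each of modulus at least $c$ on the tube. By Lemma \ref{L:l}, they absorb the unbounded numerators $\lambda_\mu$ and $(a,\mu)+\frac{\eps_1}2(\mu,\mu)$, and the product of these in \eqref{E:r3}. Thus all the explicit rational coefficients are bounded by $e^{C|\mu|^2}$, uniformly in $\eps\in\RR^2$.

Each term is divisible by $q_0^{(\mu,\mu)/2}$, and $(\mu,\mu)\geq 2$. So its coefficient of $q_0^d$ is estimated in the norm $\|\cdot\|_{2d-2}$. Adding the three equations, we get
$$
X\ll\sum_{\mu\ne0}\zeta^{(\mu,\mu)/2}\exp\bigl(C(\mu,\mu)(1+X)\bigr).
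$$
The right side is holomorphic near $(\zeta,X)=(0,0)$, has non-negative Taylor coefficients, and is divisible by $\zeta$. By induction, $X$ is majorized by the solution of the corresponding equation. This solution converges and does not depend on $\eps$. As $\varrho\ge c$ on $Y$ and $\eps'$ ranges over $\RR^2$, the bounds for $F$ and $S$ follow.

\emph{Step 3: the series $\cN$.} The denominators of $F_\beta$ and $S_\beta$ have $O(|\beta|^3)$ factors $\chi_{\alpha,m,n}$ with $0\le m,n\le|\beta|$. For $|\Im\eps_j|\le c|\beta|^{-4}$, each of them has $|\chi^*/\chi|\le1+C|\beta|^{-3}$. By Lemma \ref{L:BW} the bounds of Step 2 extend to this strip. Hence $\partial_{\eps_1}\partial_{\eps_2}F_\beta$ and $\partial_{\eps_1}S_\beta$ are bounded by $C^{|\beta|}$ on $\RR^2$. By \eqref{E:N}, $\ln\cN$ is an average of $\partial_{\eps_1}\partial_{\eps_2}F$ plus an average of $\partial_{\eps_1}S$, both over real points. This gives the bound for $\cN$.
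\end{proof}

\section{Proof of the main theorem}\label{S:proof}

We now apply Lemma \ref{L:BW} in the variables $\eps_1,\eps_2$, with $a$ fixed. The loss is controlled by the following count.

\begin{Lem}\label{L:count}
Let $c\le|\alpha(a)|\le C$ and $0<|\eps|\le1$, and assume \eqref{E:nr} for $m,n\le3b$. Then
$$
\sum_{m,n}\omega(m,n)\ln\bigl|\chi^*_{\alpha,m,n}/\chi_{\alpha,m,n}\bigr|\le Cb .
$$
\end{Lem}

\begin{proof}
Put $u=m|\eps_1|$ and $v=n|\eps_2|$. Let $p_1\ge p_2$ be the two largest of the numbers $|\alpha(a)|,u,v$. The triangle inequality gives $|\chi^*|\le|\chi|+4p_2$. So each logarithm is at most $\ln(1+4p_2/|\chi|)$.

First consider the terms with $p_1\ge4p_2$. Here $|\chi|\ge p_1/2$, so the logarithm is at most $8p_2/p_1$. Counted with multiplicity $\omega$, there are $O(b)$ pairs $(m,n)$ in each of the regions
$$
s\le m\le2s,\qquad s\le n\le2s,\qquad s\le m/n\le2s,
$$
uniformly in $s>0$. Thus for each $j$ there are $O(b)$ pairs with $2^{-j-1}<p_2/p_1\le2^{-j}$. Summing over $j$, these terms contribute $O(b)$.

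Now let $p_1<4p_2$. By symmetry it suffices to treat the terms with $u\ge v$. Both $u$ and $\max(|\alpha(a)|,v)$ then lie between $p_2$ and $p_1$. Hence $u\ge c$ and
$$
M_n/4\le m\le4M_n,\qquad\text{where}\quad M_n=\max(|\alpha(a)|,n|\eps_2|)/|\eps_1| .
$$
Fix $n$ and order these $m$ by increasing $|\chi|$. By \eqref{E:nr}, the first logarithm is at most
$$
\ln(1+4u)+\kappa(1+2u)/|\eps|\le Cm\le CM_n .
$$
The values of $\chi$ lie on an arithmetic progression with step $\eps_1$, so the $(j+1)$-st has $|\chi|\ge j|\eps_1|/2$. The remaining logarithms therefore add up to at most $\sum_{j\le4M_n}\ln(1+8M_n/j)\le CM_n$.

For $n=0$ the multiplicities are at most $12b/M_0$, so the contribution is $O(b)$. For $n\ge1$ the multiplicities are $1$, and $mn\le b$ forces $nM_n\le4b$. Since $M_n$ is non-decreasing, the sum of $M_n$ over these $n$ is at most $4b$.
\end{proof}

\subsection{Proof of Theorem \ref{T:coef}}
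Multiplying $(a,\eps)$ by a number of modulus one changes neither \eqref{E:nr} nor $|\cF_{P,\beta}|$. Since $\Omega$ is compact and consists of regular elements, we may thus assume that $\Im a$ lies in a fixed compact set $Y$ of regular elements.

By Proposition \ref{P:real}, the coefficients of $\qq^\beta$ in the four series \eqref{E:four} are bounded by $C^{|\beta|}$ for real $\eps$. By Corollary \ref{C:den} and Lemmas \ref{L:BW} and \ref{L:count}, they obey a bound of the same form at the given complex $\eps$. This also applies in all lower degrees, so $|(\ln\cN)_\beta|\le C^{|\beta|}$. It remains to use
$$
\cF_P=F(\eps_1,0)+F(0,\eps_2)+\eps_2S(0,\eps_2)-F(0,0)+\eps_1\eps_2\ln\cN .\qquad\qed
$$

\subsection{Proof of Theorem \ref{T:main}}
If $|\eps|\le c/|\beta|$ with $c$ small, then $|\chi_{\alpha,m,n}|\ge|\alpha(a)|/2\ge e^{-\kappa/|\eps|}$ for all $m,n\le3|\beta|$. So $\cF_{P,\beta}$ is holomorphic and bounded by $C^{|\beta|}$ on this polydisc. With $\tau=|\beta||\eps|/c$, Cauchy's inequality gives $|\cF^{(k)}_{P,\beta}|\le C^{|\beta|}\tau^k$ for all $\eps$.

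At a non-resonant point we claim that
$$
\Bigl|\cF_{P,\beta}-\sum_{k<N}\cF_{P,\beta}^{(k)}\Bigr|\le2C^{|\beta|}(4\tau)^N .
$$
For $\tau\le1/2$ this follows by summing the tail of the Taylor series. For $\tau>1/2$ we bound each of the $N+1$ terms separately, using Theorem \ref{T:coef} for the first one.

Now use $|\beta|^N\le N!\,e^{|\beta|}$ and sum over $\beta$, with $r=1/(2eC)$. This proves the convergence of $\cF_P$ and of all $\cF^{(k)}_P$, and it proves (3). Statement (2) is the case $N=1$, combined with \eqref{E:BE}. Finally, $Z_P=\exp(\cF_P/\eps_1\eps_2)$ converges and does not vanish. \qed

\subsection{Proof of Corollary \ref{C:borel}}
Let $\eps=zb$, with $z$ in the disc $\Re(1/z)>s$. Then $|\chi_{\alpha,m,n}|\ge s|z||\alpha(a)|$ for all $m,n$. For large $s$ all these points are $1$-non-resonant and have $|\eps|\le1$. So $\cF_P(a,zb)$ is holomorphic on the disc and satisfies Theorem \ref{T:main}(3) uniformly there.

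Nevanlinna's theorem \cite{So} states that these two properties imply Borel summability. That is, the Borel transform continues analytically along $\RR_{\geq0}$ with at most exponential growth, and its Laplace transform is the given function. \qed

\subsection{Proof of Proposition \ref{P:sharp}}
(1) Write $\eps_1=\eps_2=\hbar\in(0,1]$. The coefficient $Z_{G,d}$ of $Q^d$ is homogeneous of degree $-2hd$, where $h\ge2$ is the dual Coxeter number. Let $\eta$ be as in the proof of Proposition \ref{P:real}. Put $y^2=y_0^2+d\hbar^2$, with $y_0$ large in terms of $a$. Proposition \ref{P:real}, Cauchy's inequality in $Q$ and homogeneity give
$$
|Z_{G,d}(a+(z+iy)\eta)|\le C^dy^{-2hd}e^{y^2/\hbar^2},\qquad z\in\RR .
$$
Apply Lemma \ref{L:BW} at $z=-iy$. Since $a$ is imaginary, $|\chi_{\alpha,m,n}|\ge(m+n)\hbar$. The logarithm of the loss is thus at most
$$
\sum_{mn\le d}\frac{Cy}{(m+n)\hbar}\le\frac{Cy\sqrt d}{\hbar}\le\frac{Cy^2}{\hbar^2}.
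$$
Hence $|Z_{G,d}(a)|\le e^{C/\hbar^2}C^d(d\hbar^2)^{-hd}$. So $Z_G$ is entire, and $\hbar^2\ln|Z_G|\le C(1+|Q|^{1/h})$.

Suppose that $Z_G$ has no zeros for $|Q|\le r'$. The Borel--Carath\'eodory inequality then gives $|F_1|\,r'\le C(1+r'^{1/h})$, where $F_1$ is the coefficient of $Q$ in $F$. This bounds $r'$ for small $\hbar$, provided that $F_1(a,0,0)\ne0$. By \eqref{E:r3},
$$
F_1(a,0,0)=\sum_{(\mu,\mu)=2}(a,\mu)^2/l^G_\mu\big|_{\eps=0}.
$$
For a long root $\alpha$, the terms $\mu=\pm\alpha^\vee$ are equal and have a double pole along $\alpha=0$. The other terms have at most simple poles there. So $F_1(a,0,0)\ne0$ for generic $a$.

(2) Take $\eps=(1/m,i/m)$ with $m$ large, and use $\chi=\chi_{\alpha,m,1}$ as the coordinate on $\hh$. The function $\chi F_m$ is holomorphic for $|\chi|\le1/(2m)$. The boundary circle is $1$-non-resonant, so $|\chi F_m|\le C_1^m$ on the disc, with an absolute constant $C_1$.

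By \eqref{E:res}, the value at $\chi=0$ is $\eps_1\eps_2\rho_{\alpha+\delta,m}$. The inverse of $\rho_{\alpha+\delta,m}$ is the product of the non-zero $j\eps_1+k\eps_2$ with $-m<j\le m$ and $k\in\{0,1\}$. So this value has modulus at least $m^{-2}16^{-m}$.

For large $\kappa$, the Schwarz lemma now gives $|F_m|\ge\frac12m^{-2}(e^\kappa/16)^m$ on the circle $|\chi|=e^{-\kappa m}$. This circle consists of $\kappa$-non-resonant points of $\Omega$, where Theorem \ref{T:main} gives $|F_m|\le Cr^{-m}$. Letting $m\to\infty$, we obtain $r\le16e^{-\kappa}$. \qed

\end{document}
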